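# On the Algebraic K-Theory of Finite Spectra of Type $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every prime $p$ and height $n\ge 1$, the algebraic K-theory of the category of finite $p$-local spectra of type $\ge n$ agrees with that of $\mathbb F_p$ after inverting $p$. In particular, its Grothendieck group is the sum of $\mathbb Z$ and a $p$-primary torsion group. This settles, away from $p$, a problem of Hovey and Strickland whose answer was known for $n\le 2$. We also prove that $K(L_n^fR)\to K(L_nR)$ becomes an equivalence after inverting $p$ for every ring spectrum $R$, although the telescope conjecture is false.

The proof uses asymptotically defined endomorphisms of the identity to cut a twisted projective space by hypersurfaces of $p$-power degree.

## 1 Introduction

All categories in this paper are $\infty$-categories, and K-theory is nonconnective.

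### 1.1 Background and overview

#### Finite spectra of type $n$

By Hopkins and Smith [HS], the nonzero thick subcategories of finite $p$-local spectra are the categories $\mathrm{Sp}^\omega_{\ge n}$ of spectra of type $\ge n$. If we do not allow retracts, the classification becomes a question in K-theory. Indeed, by Thomason [Tho], the dense stable subcategories of $\mathrm{Sp}^\omega_{\ge n}$ correspond to the subgroups of $K_0(\mathrm{Sp}^\omega_{\ge n})$. Determining this group is one of the problems of Hovey and Strickland [HoSt, §16].

There is one evident invariant. Let $I_n=(p,v_1,\dots,v_{n-1})\subset MU_*$. For $X$ of type $\ge n$, the localization of $MU_*X$ at the prime $I_n$ has finite length, and we set
$$\chi_n(X)=\operatorname{length}\,(MU_{\rm even}X)_{I_n}-\operatorname{length}\,(MU_{\rm odd}X)_{I_n}.$$

The case $n=1$ is classical. Levy [Lev] treated $n=2$, describing $K(\mathrm{Sp}^\omega_{\ge2})$ through the K-theory of discrete rings and topological cyclic homology. His work relies on the height one telescope conjecture. For $n\ge3$ the problem involves $T(2)$-local spectra, where the telescope conjecture fails by Burklund, Hahn, Levy and Schlank [BHLS]. To our knowledge, even the rank of $K_0(\mathrm{Sp}^\omega_{\ge n})$ was unknown in this range.

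**Theorem A** (Theorem 6.1). *For every prime $p$ and every $n\ge1$,*
$$K(\mathrm{Sp}^\omega_{\ge n})[1/p]\simeq K(\mathbb F_p)[1/p].$$
*The kernel and cokernel of $\chi_n\colon K_0(\mathrm{Sp}^\omega_{\ge n})\to\mathbb Z$ are $p$-primary torsion groups.*

We do not determine the $p$-primary torsion. It cannot be dropped from the statement: Levy found infinitely many $2$-torsion classes in $K_0$ when $n=p=2$.

#### The chromatic tower

Waldhausen [Wal] proposed studying the K-theory of the sphere through the chromatic localizations. These come in a finite form $L_n^f$ and a Morava form $L_n$, which differ for $n\ge2$. Away from $p$, K-theory does not see the difference.

**Theorem B** (Theorem 6.3). *For every ring spectrum $R$ and every $n\ge1$, the maps*
$$K(L_n^fR)\to K(L_nR),\qquad K(\mathrm{Sp}_{T(n)}^\omega)\to K(\mathrm{Sp}_{K(n)}^\omega)$$
*become equivalences after inverting $p$.*

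For the sphere we also compute the resulting groups (Corollary 6.2). Both theorems follow from a statement about arbitrary localizing invariants.

**Theorem C** (Theorem 4.5). *Let $\mathbb E$ be a localizing invariant that preserves filtered colimits, and let $n\ge1$. Then the kernel of*
$$\pi_*\mathbb E(\mathrm{Sp}^\omega_{T(n)})\to\pi_*\mathbb E\big(\mathrm{Sp}^\omega_{T(n)}\otimes\operatorname{Perf}(MU)\big)$$
*is $p$-primary torsion.*

### 1.2 Methods

#### Multisections

Theorem C is proved by a transfer argument, in the tradition of the descent theorems of [CMNN]. The difficulty is that $MU$ is not finite, so there is no transfer to use.

We write $MU$ as a colimit of rings $X(m)$ with homology polynomial on $m-1$ generators, and regard $X(m)$ as a twisted affine space. Its projective closure is a graded ring with homology $\mathbb Z_{(p)}[b_0,\dots,b_{m-1}]$. At height $n$, the Morava stabilizer group provides $m-1$ invariant hypersurfaces of $p$-power degree whose intersection misses the hyperplane $b_0=0$. This intersection is a finite multisection, and it replaces the missing transfer.

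#### Asymptotically defined endomorphisms of the identity

To cut a K-theory class by a hypersurface, we need the equation of the hypersurface to be a natural transformation. We only obtain self-maps of individual objects, after passing to a power that depends on the object.

We resolve this with the idea of Keidar [Kei]. He reformulates the periodicity theorem by presenting $\mathrm{Sp}^\omega_{\ge n}$ as a sequential colimit of categories, each carrying a natural power of $v_n$, and uses this to construct telescopic Picard elements. We give a similar presentation for the equations of our hypersurfaces. Every K-theory class comes from a finite stage of the colimit, and there the cofiber of the equation is an exact functor.

#### Lifting primitives

To realize the equations in homotopy, we use that a primitive class in the $MU$-homology of an $\mathbb E_2$-ring has a spherical power (Theorem 2.3). We do not claim this principle as new. It generalizes the periodicity theorem of [HS], and Burklund has lectured on deriving periodicity from vanishing lines in synthetic spectra [Bu2]. A reduction of equivariant periodicity to algebra appears in [BHLM]. We include a proof of the form we need.

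### 1.3 Organization

Section 2 proves the lifting theorem for primitives. Section 3 constructs the twisted projective space and its hypersurfaces. Section 4 constructs the asymptotically defined endomorphisms and proves Theorem C. Section 5 computes the K-theory of torsion $MU$-modules, and Section 6 deduces Theorems A and B.

### 1.4 Conventions

1. Spectra are $p$-local, except for the values of localizing invariants. We write $K'=K[1/p]$.
2. An *exact sequence* of small idempotent complete stable categories is a Verdier sequence up to idempotent completion. Finite localizations give exact sequences on compact objects, and tensor products preserve exact sequences.
3. A *localizing invariant* is a functor to spectra that takes exact sequences to cofiber sequences. It is *finitary* if it preserves filtered colimits, as $K$ does [BGT]. A cofiber sequence of exact functors $\Phi'\to\Phi\to\Phi''$ gives $\Phi=\Phi'+\Phi''$ on any localizing invariant. In particular, even suspensions act as the identity.
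4. We fix a finite spectrum $F$ of type $n\ge1$. For a ring spectrum $A$, let $\mathcal T_n(A)$ be the thick subcategory of right $A$-modules generated by $L_n^fF\otimes A$. Then $\mathcal T_n:=\mathcal T_n(\mathbb S)\simeq\mathrm{Sp}^\omega_{T(n)}$ and $\mathcal T_n(A)\simeq\mathcal T_n\otimes\operatorname{Perf}(A)$. There are exact sequences
$$\mathrm{Sp}^\omega_{\ge n+1}\to\mathrm{Sp}^\omega_{\ge n}\to\mathcal T_n,\qquad \mathcal T_n\to\operatorname{Perf}(L_n^f\mathbb S)\to\operatorname{Perf}(L_{n-1}^f\mathbb S).\tag{1}$$
5. We use that $L_n^f$ and $L_n$ are smashing, and that $MU\otimes L_n^fF\simeq MU\otimes L_nF\simeq v_n^{-1}MU\otimes F$; see [Rav].
6. $E$ is Morava E-theory of height $n$ over $\mathbb F_{p^n}$, with maximal ideal $\mathfrak m\subset E_0$ and extended stabilizer group $\mathbb G_n$.

## 2 Lifting primitives

In this section we show that comodule primitives become spherical after taking a $p$-power. The input is a vanishing line of arbitrarily small slope.

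### 2.1 Vanishing lines

The following lemma is a form of J. Smith's construction; compare [Rav, Appendix C].

**Lemma 2.1.** *For every $\varepsilon>0$ there is a nonzero finite spectrum $Y$, with cells in nonnegative even dimensions, such that $\operatorname{Ext}^{s,w}_{MU_*MU}(MU_*,MU_*Y)=0$ whenever $s>\varepsilon(w-s)$.*

*Proof.* We may replace $MU$ by $BP$. Let $P_*=BP_*BP/(p,v_1,\dots)=\mathbb F_p[t_1,t_2,\dots]$. Choose $r$ such that $D=2p^r(p-1)$ satisfies $\varepsilon(D-1)\ge1$. The quotient
$$P(r)_*=P_*/(t_1^{p^r},t_2^{p^{r-1}},\dots,t_r^p,t_{r+1},\dots)$$
is the coordinate ring of a finite group scheme $\Gamma$, and it agrees with $P_*$ below degree $D$. The matrix coefficients of $V=\widetilde H_*(\mathbb{CP}^{p^r};\mathbb F_p)$ generate $P(r)_*$. Thus $\Gamma$ is a closed subgroup of the $r$-th Frobenius kernel of $GL(V)$.

The $r$-th Steinberg module is injective over this Frobenius kernel [Jan, II.10], and hence over $\Gamma$. It is the indecomposable tilting module of highest weight $(p^r-1)\rho$. This partition has distinct parts, so the module is a summand of some $V^{\otimes k}$ [BK]. Since $\mathbb F_p[\Sigma_k]$ surjects onto $\operatorname{End}_{GL(V)}(V^{\otimes k})$ [DP], the summand is cut out by an idempotent of $\mathbb F_p[\Sigma_k]$. This idempotent lifts to $\mathbb Z_{(p)}[\Sigma_k]$. It therefore splits off a summand $Y$ of $(\Sigma^\infty\mathbb{CP}^{p^r})^{\otimes k}$ whose homology is nonzero and injective over $P(r)_*$.

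Put $C=P_*\,\square_{P(r)_*}\mathbb F_p$. Let $M$ be a connective $P_*$-comodule that is injective over $P(r)_*$. The comodules $C\otimes(C/\mathbb F_p)^{\otimes s}\otimes M$ form an injective resolution of $M$. As $C/\mathbb F_p$ begins in degree $D$, we get $\operatorname{Ext}^{s,w}_{P_*}(\mathbb F_p,M)=0$ for $w<Ds$.

Filter $BP_*Y/p$ by the powers of $(v_1,v_2,\dots)$. The filtration is finite in each degree, and its quotients are comodules $M$ of the above kind. So $\operatorname{Ext}^{s,w}(BP_*Y/p)=0$ for $w<Ds$. By Nakayama's lemma the same holds for $BP_*Y$. Finally, $s\ge0$ and $s>\varepsilon(w-s)$ imply $w<Ds$. ∎

Let $\mathrm{Syn}$ be the category of $p$-local $MU$-synthetic spectra, with its lax symmetric monoidal functor $\nu\colon\mathrm{Sp}\to\mathrm{Syn}$. We use the following facts from [Pst] and [BHS, §9 and Appendix A].

- **(S1)** $\mathrm{Syn}$ is generated by the compact invertible spheres $S^{t,w}=\Sigma^{t-w}\nu S^w$. There is a map $\tau\colon S^{0,-1}\to S^{0,0}$, and inverting $\tau$ is a finite localization onto $\mathrm{Sp}$.
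- **(S2)** The spheres with $t\ge w$ generate the connective part of a t-structure compatible with $\otimes$. The Whitehead tower of $\tau^{-1}\nu X$ has terms $\Sigma^{0,-k}\nu X$ and transition maps $\tau$.
- **(S3)** $\pi_{t,w}(\nu X/\tau)=\operatorname{Ext}^{w-t,w}(MU_*,MU_*X)$. For $t=w$, reduction from $\pi_{t,t}\nu X=\pi_tX$ is the Hurewicz map.
- **(S4)** $\nu X$ is $\tau$-complete for bounded below $X$, and $\pi_{*,*}S^{0,0}\otimes\mathbb Q=\mathbb Q[\tau]$.

Given $\varepsilon>0$, put $\omega(t,w)=\varepsilon t+t-w$. Let $\mathrm{Syn}_{\ge r}$ be generated under colimits and extensions by the spheres with $\omega(t,w)\ge r$. Note that $\mathrm{Syn}_{\ge r}\otimes\mathrm{Syn}_{\ge r'}\subseteq\mathrm{Syn}_{\ge r+r'}$. The next lemma is the genericity argument of [HPS].

**Lemma 2.2.** *For every $\varepsilon>0$ there are $b,c\ge0$ such that $\tau^c\,\pi_{t,w}Z=0$ whenever $Z\in\mathrm{Syn}_{\ge r}$ and $\omega(t,w)<r-b$.*

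*Proof.* Let $\mathcal V$ consist of the compact $M$ for which there are $b,c$ with $\tau^c\pi_{t,w}(M\otimes Z)=0$ for all such $r,Z,t,w$. Multiplication by $\tau$ raises $\omega$ by $1$, so the long exact sequence shows that $\mathcal V$ is thick. It contains every compact $M$ with $\tau^{-1}M=0$, since $\tau$ is nilpotent on such an $M$.

Let $Y$ be as in Lemma 2.1. By (S3), $\tau\colon\pi_{t,w+1}\nu Y\to\pi_{t,w}\nu Y$ is onto when $\omega(t,w)<0$. By $\tau$-completeness, $\pi_{t,w}\nu Y=0$ in that range. It follows that $\pi_{t,w}(\nu Y\otimes Z)=0$ for $\omega(t,w)<r$ and $Z\in\mathrm{Syn}_{\ge r}$. Indeed, this holds for the generating spheres, and for fixed $w$ it is a connectivity condition on $\operatorname{map}(S^{0,w},\nu Y\otimes Z)$. Hence $\nu Y\in\mathcal V$.

By (S1), the quotient of $\mathrm{Syn}^\omega$ by the $\tau$-torsion objects embeds fully in finite spectra. The spectrum $Y$ has type $0$, so it generates the sphere as a thick subcategory. Therefore $S^{0,0}\in\mathcal V$. ∎

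### 2.2 The lifting theorem

**Theorem 2.3.** *Let $A$ be an $\mathbb E_2$-ring, and let $x\in MU_dA$ be a comodule primitive of even degree. Then $x^N$ lies in the image of $\pi_{Nd}A$ for some power $N$ of $p$.*

*Proof.* By (S2), the objects $\mathcal A^k=\Sigma^{0,-k}\nu A$ form a filtered $\mathbb E_2$-algebra. We view $x$ as a map $S^{d,d}\to\mathcal A^0/\mathcal A^1$.

By (S2) and compactness, its boundary $S^{d-1,d}\to\mathcal A^1$ factors through an object $Q$ built from finitely many cells $S^{t,w}$ with $t-w\ge1$. Let $P$ be the cofiber of $S^{d-1,d}\to Q$. Filter $P$ by $P^0=P$, $P^1=Q$ and $P^2=0$. We obtain a filtered map $P^\bullet\to\mathcal A^\bullet$ that induces $x$ on $\operatorname{gr}^0$.

Choose $\varepsilon$ so small that $\Sigma^{-d,-d}Q\in\mathrm{Syn}_{\ge1/2}$, and take $b,c$ from Lemma 2.2. Fix an integer $k>\max(2b,c)$.

Let $\mathcal D=\bigoplus_N\mathcal D_N$ be the free filtered $\mathbb E_2$-algebra on $P^\bullet$. It maps to $\mathcal A^\bullet$. The object $\operatorname{gr}^j\mathcal D_N$ is a colimit of copies of $(S^{d,d})^{\otimes(N-j)}\otimes Q^{\otimes j}$, and $\mathcal D_N^j=0$ for $j>N$. This has two consequences.

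- (a) Each $\operatorname{gr}^j\mathcal D_N$ is connective. By (S4), the group $\pi_{Nd-1,Nd}\operatorname{gr}^j\mathcal D_N$ is torsion.
- (b) We have $\Sigma^{-Nd,-Nd}\mathcal D_N^k\in\mathrm{Syn}_{\ge k/2}$. By Lemma 2.2, $\tau^c$ kills $\pi_{Nd-1,Nd}\mathcal D_N^k$ for every $N$.

The spectral sequence of $\mathcal D$ is multiplicative and graded commutative. Let $\bar x$ be the fundamental class of $\operatorname{gr}^0\mathcal D_1=S^{d,d}$. Suppose a power $z$ of $\bar x$ survives to the $j$-th page. Then $d_jz$ is $p$-power torsion by (a), so
$$d_j(z^{p^a})=p^az^{p^a-1}d_jz=0\qquad\text{for } a\gg0.$$
After finitely many steps we find a $p$-power $N$ such that $\bar x^N$ lifts to $\pi_{Nd,Nd}(\mathcal D_N^0/\mathcal D_N^k)$.

The image $y\in\pi_{Nd,Nd}(\mathcal A^0/\mathcal A^k)$ of this lift reduces to $x^N$. By (b), the boundary of $y$ in $\mathcal A^k$ is killed by $\tau^c$, so it vanishes in $\mathcal A^{k-c}$. Hence the image of $y$ in $\mathcal A^0/\mathcal A^{k-c}$ lifts to $\mathcal A^0$. As $k-c\ge1$, (S3) completes the proof. ∎

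## 3 A twisted projective space

We construct graded $\mathbb E_2$-rings that approximate $MU$, and then find invariant hypersurfaces in them. We call the grading *weight*.

### 3.1 The homogeneous coordinate ring

The next proposition is a version of the filtration of $\Omega SU(m)$ studied in [Mit] and [HY]. The rings $X(m)$ below play the role of Ravenel's spectra of the same name.

**Proposition 3.1.** *For $m\ge1$ there are graded $\mathbb E_2$-rings $\mathcal X=\mathcal X^{(m)}=\bigoplus_{k\ge0}\mathcal X_k$, and maps $\mathcal X^{(m)}\to\mathcal X^{(m+1)}$, with the following properties.*

1. *$H_*\mathcal X=\mathbb Z_{(p)}[b_0,\dots,b_{m-1}]$, where $b_i$ has weight $1$ and degree $2i$. In particular $\mathcal X_k$ is finite, with $h(k)=\binom{k+m-1}{m-1}$ cells, all of even dimension.*
2. *Let $X(m)$ be the weight zero part of $\mathcal X[b_0^{-1}]$, where $b_0\in\pi_0\mathcal X_1$ is the bottom cell. Then $\operatorname{colim}_mX(m)\simeq MU$ as $\mathbb E_1$-rings.*

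*Proof.* Let $\mathcal Q_k$ be the space of isomorphism classes of tuples $(V,T,e_1,\dots,e_m)$. Here $V$ is a complex vector space of dimension $k$, the operator $T$ has eigenvalues in the open unit disc, and the $e_l$ generate $V$ as a $\mathbb C[T]$-module.

A configuration of little discs $\varphi_1,\dots,\varphi_r$ sends $r$ such tuples to
$$\Big(\bigoplus_iV_i,\ \bigoplus_i\varphi_i(T_i),\ \big(\textstyle\sum_ie_{i,l}\big)_l\Big).$$
The new vectors generate because the operators $\varphi_i(T_i)$ have disjoint spectra. So $\mathcal Q=\coprod_k\mathcal Q_k$ is an $\mathbb E_2$-monoid, and the tautological bundle gives an $\mathbb E_2$-map $\mathcal Q\to\coprod_kBU(k)$. Appending $e_{m+1}=0$ makes these maps compatible as $m$ varies.

Rescaling $T$ identifies $\mathcal Q_k$, up to weak equivalence, with the smooth variety of submodules of $\mathbb C[z]^m$ of codimension $k$. Such a submodule has a unique basis in Hermite normal form
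$$f_ie_i+\sum_{j<i}g_{ij}e_j,\qquad f_i\text{ monic of degree }k_i,\qquad\deg g_{ij}<k_j.$$
This paves the variety by affine spaces indexed by the tuples $(k_1,\dots,k_m)$ with sum $k$. By Poincaré duality, $H_*\mathcal Q_k$ is free of rank $h(k)$.

Now $\mathcal Q_1\simeq\mathbb{CP}^{m-1}$, and the composite
$$\operatorname{Sym}^kH_*\mathbb{CP}^{m-1}\to H_*\mathcal Q_k\to H_*BU(k)=\operatorname{Sym}^kH_*\mathbb{CP}^\infty$$
is split injective. Comparing ranks, the first map is an isomorphism.

The rank map $\mathbb Z\times BU\to\mathbb Z$ has an $\mathbb E_2$-section, obtained by looping $BU(1)\to BU$ twice. So $V\mapsto V-\mathbb C^k$ is an $\mathbb E_2$-map $\mathcal Q\to BU$. Let $\mathcal X$ be its Thom spectrum, graded by $k$. The Thom isomorphism gives (1).

There are compatible graded $\mathbb E_2$-maps from $\mathcal X^{(m)}$ to the ring that is $MU$ in every weight, and they take $b_0$ to a unit. The induced map $\operatorname{colim}X(m)\to MU$ is a homology isomorphism of connective spectra. This gives (2). ∎

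### 3.2 Invariant hypersurfaces

Fix $m$. We have $E_*\mathcal X=E_*[b_0,\dots,b_{m-1}]$, where $b_i\in E_{2i}\mathcal X_1$ comes from the $2i$-skeleton and maps to the fundamental class of its top cell. For $g\in\mathbb G_n$ it follows that
$$gb_i-b_i\in E_*\{b_0,\dots,b_{i-1}\}.\tag{2}$$

**Lemma 3.2.** *There are a power $d$ of $p$ and elements $w_s\in E_{2sd}\mathcal X_d$, for $1\le s\le m-1$, such that*

1. *$w_s$ is $\mathbb G_n$-invariant modulo $\mathfrak m$;*
2. *$w_s\equiv b_s^d$ modulo $(\mathfrak m,b_0,\dots,b_{s-1})$.*

*Proof.* The ring $E_*\mathcal X/\mathfrak m$ is generated by finitely many of its homogeneous pieces, each of which is a finite set. So $\mathbb G_n$ acts on it through a finite quotient $G$. Let $P\le G$ be a Sylow $p$-subgroup and put $d=|P|$. The element
$$\frac1{[G:P]}\sum_{g\in G/P}\ \prod_{h\in P}gh\,b_s\ \in\ E_*\mathcal X/\mathfrak m$$
is invariant. By (2), it is congruent to $b_s^d$ modulo $(b_0,\dots,b_{s-1})$. Let $w_s$ be any homogeneous lift. ∎

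**Proposition 3.3.** *Let $R$ be an $\mathbb E_2$-ring whose underlying spectrum is finite of type $\ge n$. For each $s$ there are a $p$-power $N$ and a class in $\pi_{2sdN}(L_n^fR\otimes\mathcal X_{dN})$ whose $E$-Hurewicz image is $1\otimes w_s^N$.*

*Proof.* Let $A=L_n^fR\otimes\mathcal X$. The ideal $\mathfrak mE_*A$ is nilpotent and contains $p$. By Lemma 3.2(1) and the binomial theorem, $1\otimes w_s^{p^a}$ is $\mathbb G_n$-invariant for $a\gg0$.

The comodule $MU_*A=v_n^{-1}MU_*(R\otimes\mathcal X)$ is $I_n$-power torsion and $v_n$-periodic. For such a comodule, Morava's change of rings theorem [Dev] identifies the primitives with the $\mathbb G_n$-invariants of $E_*A$. So $1\otimes w_s^{p^a}$ comes from a primitive of $MU_*A$. Apply Theorem 2.3 to it, and take the component of the appropriate weight. ∎

## 4 Asymptotically defined endomorphisms and transfers

In this section we turn the $w_s$ into asymptotically defined endomorphisms of the identity of a category of graded modules. We then use them to prove Theorem C.

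### 4.1 Graded modules

For a graded right $\mathcal X$-module $M$, define its weight shift by $M\langle a\rangle_k=M_{k-a}$. Let $\mathcal G$ be the thick subcategory generated by the weight shifts of $L_n^fF\otimes\mathcal X$. Its objects are compact among $L_n^f$-local graded modules.

Let $J\to\mathbb S$ be the fiber of the unit of $\operatorname{End}(F)$, and let $R_j$ be the cofiber of $J^{\otimes j}\to\mathbb S$. It is a finite spectrum of type $\ge n$. Burklund's theorem [Bu1, Theorem 1.5] says that if the cofiber of a map $J\to\mathbb S$ has a unital multiplication, then the cofiber of its $j$-th tensor power is an $\mathbb E_{j-1}$-ring. In particular, $R_j$ is an $\mathbb E_2$-ring for $j\ge3$.

**Lemma 4.1.** *Let $M\in\mathcal G$.*

1. *Each $M_k$ lies in $\mathcal T_n$, and $M_k=0$ if $E_*M_k=0$.*
2. *$E_*M$ is a finitely generated $E_*\mathcal X$-module killed by a power of $\mathfrak m$.*
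3. *The module map $J^{\otimes a}\otimes M\to M$ is null for some $a$.*

*Proof.* The first claim of (1), as well as (2) and (3), are thick conditions that hold for the generators. For (2) we use that $E_*\mathcal X$ is noetherian, and for (3) that $F$ is an $\operatorname{End}(F)$-module.

If $E_*M_k=0$, then the ring $\operatorname{End}(M_k)$ is acyclic for all Morava K-theories, including $\mathbb F_p$. It vanishes by the nilpotence theorem [HS, Theorem 3]. ∎

Inverting $b_0$ is the finite localization away from the modules $M/b_0$. Graded $\mathcal X[b_0^{-1}]$-modules are the same as $X(m)$-modules, so we get an exact sequence
$$\mathcal G_0\to\mathcal G\to\mathcal T_n(X(m)).\tag{3}$$
For $1\le s\le m-1$, let $\mathcal G_s\subseteq\mathcal G_0$ consist of the $M$ such that $w_1,\dots,w_s$ act nilpotently on $E_*M$. These are thick subcategories, closed under weight shifts.

**Lemma 4.2.** *If $M\in\mathcal G_{m-1}$, then $M_k=0$ for $k\gg0$.*

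*Proof.* The ideal $(\mathfrak m,b_0,w_1,\dots,w_{m-1})$ acts nilpotently on $E_*M$. By Lemma 3.2(2) and induction, so does every $b_s$. Being finitely generated, $E_*M$ is then concentrated in finitely many weights. Apply Lemma 4.1(1). ∎

### 4.2 The endomorphisms

Let $\mathcal A\subseteq\mathcal G$ be a thick subcategory closed under weight shifts. Define $\mathcal A^{(j)}$ to be the category of objects $M\in\mathcal A$ equipped with a nullhomotopy of $J^{\otimes j}\otimes M\to M$. Equivalently, $M$ is equipped with a retraction $\rho\colon R_j\otimes M\to M$ of the unit map.

This category is a finite limit of idempotent complete stable categories along exact functors, so it is again such a category. Precomposition with $J^{\otimes(j+1)}\to J^{\otimes j}$ gives exact functors $\mathcal A^{(j)}\to\mathcal A^{(j+1)}$ over $\mathcal A$. The following is our counterpart of Keidar's form of the periodicity theorem [Kei, Theorem C].

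**Proposition 4.3.**

1. *The functor $\operatorname{colim}_j\mathcal A^{(j)}\to\mathcal A$ is an equivalence.*
2. *For $j\ge3$ and $1\le s\le m-1$, there are a $p$-power $N$ and a natural transformation*
$$\Sigma^{2sdN}M\langle dN\rangle\to M$$
*of functors $\mathcal A^{(j)}\to\mathcal A$ that induces multiplication by $w_s^N$ on $E_*M$.*

*Proof.* (1) The functor is essentially surjective by Lemma 4.1(3).

A morphism in $\mathcal A^{(j)}$ is a map $f\colon M\to M'$ together with a homotopy $f\rho\simeq\rho'(1\otimes f)$ relative to $M$. As $R_j/\mathbb S=\Sigma J^{\otimes j}$, there is a fiber sequence
$$\operatorname{map}_{\mathcal A^{(j)}}(M,M')\to\operatorname{map}_{\mathcal A}(M,M')\to\operatorname{map}_{\mathcal A}(\Sigma J^{\otimes j}\otimes M,M'),$$
compatible with increasing $j$. By Lemma 4.1(3), the maps $J^{\otimes(j+a)}\otimes M\to J^{\otimes j}\otimes M$ are null. So the colimit of the third terms vanishes, and the functor is fully faithful.

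(2) Proposition 3.3 for $R_j$ gives a map of graded modules
$$\Sigma^{2sdN}\mathcal X\langle dN\rangle\to L_n^fR_j\otimes\mathcal X.$$
Since $\mathcal X$ is $\mathbb E_2$, its graded modules form a monoidal category with unit $\mathcal X$. Tensor the map with $M$ and compose with $\rho$ to obtain
$$\Sigma^{2sdN}M\langle dN\rangle\to L_n^fR_j\otimes M\simeq R_j\otimes M\xrightarrow{\ \rho\ }M.$$
This is natural in $(M,\rho)$. After tensoring with $E$, the first map is $w_s^N$ followed by the unit of $R_j$. Since $\rho$ retracts the unit, the composite induces $w_s^N$. ∎

### 4.3 The transfer

Let $\mathbb E$ be a finitary localizing invariant. We write $t$ for the action of $\langle1\rangle$ on $\mathbb E(\mathcal G_s)$ and on $\mathbb E(\mathcal G)$.

**Lemma 4.4.** *For every $\xi\in\pi_i\mathbb E(\mathcal G_{s-1})$ there is a $p$-power $d_s$ such that $(1-t^{d_s})\xi$ lifts to $\pi_i\mathbb E(\mathcal G_s)$.*

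*Proof.* By Proposition 4.3(1), $\xi$ lifts to a class $\xi'\in\pi_i\mathbb E(\mathcal G_{s-1}^{(j)})$ for some $j\ge3$.

Let $\kappa$ be the cofiber of the natural transformation in Proposition 4.3(2), and put $d_s=dN$. The element $w_s^{2N}$ kills $E_*\kappa(M)$. So $\kappa$ is an exact functor $\mathcal G_{s-1}^{(j)}\to\mathcal G_s$. By additivity, $\kappa(\xi')$ maps to $(1-t^{d_s})\xi$. ∎

**Theorem 4.5.** *For every finitary localizing invariant $\mathbb E$, the kernel of*
$$\pi_*\mathbb E(\mathcal T_n)\to\pi_*\mathbb E(\mathcal T_n(MU))$$
*is $p$-primary torsion.*

*Proof.* Let $\xi\in\pi_i\mathbb E(\mathcal T_n)$ lie in the kernel. By Proposition 3.1(2), $\mathcal T_n(MU)=\operatorname{colim}_m\mathcal T_n(X(m))$. So $\xi$ vanishes in $\pi_i\mathbb E(\mathcal T_n(X(m)))$ for some $m$, which we now fix.

Let $\iota\colon\mathcal T_n\to\mathcal G$ be the functor $Y\mapsto Y\otimes\mathcal X$. By the exact sequence (3), $\iota\xi$ lifts to $\mathcal G_0$. Applying Lemma 4.4 for $s=1,\dots,m-1$, we find $p$-powers $d_s$ such that
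$$\eta=\prod_{s=1}^{m-1}(1-t^{d_s})\,\iota\xi\ \in\ \pi_i\mathbb E(\mathcal G)$$
lifts to $\mathcal G_{m-1}$.

Consider the exact functors $\operatorname{ev}_k\colon\mathcal G\to\mathcal T_n$ given by $M\mapsto M_k$. By Lemma 4.2, $\mathcal G_{m-1}$ is the increasing union over $k_0$ of the thick subcategories on which $\operatorname{ev}_k$ vanishes for all $k\ge k_0$. The lift of $\eta$ comes from one of them. Hence $\operatorname{ev}_k\eta=0$ for $k\gg0$.

On the other hand, $\operatorname{ev}_k\circ\langle a\rangle\circ\iota$ is the functor $-\otimes\mathcal X_{k-a}$. For $k\ge a$, the cells of $\mathcal X_{k-a}$ filter this functor by $h(k-a)$ even suspensions of the identity. So
$$\operatorname{ev}_k(t^a\iota\xi)=h(k-a)\,\xi.$$
The function $h$ is a polynomial of degree $m-1$ with leading coefficient $1/(m-1)!$. Applying the $m-1$ difference operators with steps $d_1,\dots,d_{m-1}$ to it gives the constant $d_1\cdots d_{m-1}$. Thus for $k\gg0$,
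$$0=\operatorname{ev}_k\eta=d_1\cdots d_{m-1}\,\xi.\qquad∎$$

## 5 Torsion modules over complex cobordism

Let $\mathcal M_n\subseteq\operatorname{Perf}(MU)$ be the thick subcategory generated by $F\otimes MU$. Equivalently, it consists of the perfect modules on which $v_0=p,v_1,\dots,v_{n-1}$ act nilpotently. Tensoring (1) with $\operatorname{Perf}(MU)$ gives an exact sequence
$$\mathcal M_{n+1}\to\mathcal M_n\to\mathcal T_n(MU).\tag{4}$$

In this section we compute $K'(\mathcal M_n)$ by a dévissage in the style of [BM]. For $n\ge1$, the objects of $\mathrm{Sp}^\omega_{\ge n}$ and $\mathcal M_n$ are $p$-power torsion. So these categories are linear over the $p$-complete sphere $\mathbb S_p$, and their $K'$-groups are modules over $K'_*(\mathbb S_p)$.

**Lemma 5.1.** *For a connective $p$-local ring spectrum $\Lambda$, the fiber of $K'(\Lambda)\to K'(\pi_0\Lambda)$ does not change when $\Lambda$ is replaced by $\Lambda[1/p]$.*

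*Proof.* For a prime $\ell\ne p$, the relative K-theory modulo $\ell$ is relative topological cyclic homology modulo $\ell$ [DGM]. This vanishes because $\ell$ is invertible in $\Lambda$. So the fiber is rational. By Goodwillie's theorem [Goo], it is naturally the suspension of the relative cyclic homology of $\Lambda\otimes\mathbb Q\to\pi_0\Lambda\otimes\mathbb Q$. ∎

In particular, $K'(\mathbb S)\simeq K'(\mathbb Z_{(p)})$ and $K'(\mathbb S_p)\simeq K'(\mathbb Z_p)$.

The map $K'_*(\mathbb Z_p)\to K'_*(\mathbb F_p)$ is onto. Indeed, by Gabber's rigidity theorem [Gab] the homotopy groups of its fiber are rational, while $K'_i(\mathbb F_p)$ is finite for $i>0$ by Quillen's computation.

**Proposition 5.2.** *For $n\ge1$ there is an equivalence $K'(\mathcal M_n)\simeq K'(\mathbb F_p)$ taking $[MU/I_n]$ to $1$. This class generates $K'_*(\mathcal M_n)$ over $K'_*(\mathbb S_p)$.*

*Proof.* We may replace $MU$ by $A=MU\otimes\mathbb S_p$. The ring $A_*$ is polynomial over $\mathbb Z_p$ on generators of positive even degree, among them $v_1,\dots,v_{n-1}$. It is coherent, and finitely presented graded modules over it have finite free resolutions.

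Consider the filtered ring $\widetilde A=\tau_{\ge2*}A$. Its modules are generated by the compact objects $P_k=\tau_{\ge2*}\Sigma^{2k}A$, for $k\in\mathbb Z$, and
$$\operatorname{map}(P_k,P_l)=\tau_{\ge0}\Sigma^{2l-2k}A.$$
So they are modules over a connective ring with several objects. The heart of the resulting t-structure consists of evenly graded $A_*$-modules.

Let $M\mapsto M(1)$ be the autoequivalence taking $P_k$ to $P_{k+1}$, and let $t$ denote its action on K-theory. The filtration gives a natural map $\tau\colon\Sigma^2M(-1)\to M$. Its cofiber is base change to $A_*$, and inverting it gives $A$-modules.

We use four categories:

- $\mathcal P$, the perfect $\widetilde A$-modules on which $v_0,\dots,v_{n-1}$ are nilpotent;
- $\mathcal N\subseteq\mathcal P$, the objects on which $\tau$ is also nilpotent;
- $\mathcal P_0$, the perfect complexes of evenly graded $A_*$-modules on which $v_0,\dots,v_{n-1}$ are nilpotent;
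- $\mathcal H$, the abelian category of finitely presented, evenly graded, $I_n$-power torsion $A_*$-modules.

Inverting $\tau$ gives an exact sequence $\mathcal N\to\mathcal P\to\mathcal M_n$.

*Step 1: $K'(\mathcal P)\simeq K'(\mathcal P_0)$.* For $S\subseteq\{0,\dots,n-1\}$, put $A_S=A[v_i^{-1}:i\in S]$. By iterated localization, $K'(\mathcal P)$ is the total fiber of the cube $S\mapsto K'(\widetilde{A_S})$. Likewise, $K'(\mathcal P_0)$ is the total fiber of the cube for graded $\pi_*A_S$-modules.

At each vertex, the comparison map is a filtered colimit of maps $K'(\Lambda)\to K'(\pi_0\Lambda)$, where $\Lambda$ is the endomorphism ring of a finite sum of the $P_k$. Adding $0$ to $S$ replaces $\Lambda$ by $\Lambda[1/p]$. By Lemma 5.1, the cube of fibers consists of equivalences in that direction. So its total fiber vanishes.

*Step 2: $K(\mathcal N)\simeq K(\mathcal H)\simeq K(\mathcal P_0)$.* Since $A_*=\widetilde A/\tau$ is perfect over $\widetilde A$, every object of $\mathcal H$ lies in $\mathcal N$. Conversely, an object $M\in\mathcal N$ lies in the thick subcategory generated by the shifts of $M/\tau$. So it has finitely many nonzero homotopy objects, all in $\mathcal H$. Thus $\mathcal N$ has a bounded t-structure with heart $\mathcal H$, as does $\mathcal P_0$.

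Barwick's theorem of the heart [Bar] now gives the claim in nonnegative degrees. It remains to see that the negative K-groups vanish. By [AGH], $K_{-1}$ vanishes for any category with a bounded t-structure. Tensoring $\mathcal N$ or $\mathcal P_0$ with $\operatorname{Perf}(\mathbb S[\mathbb Z^r])$ replaces $A_*$ by a Laurent polynomial ring over it. This ring is again regular and coherent, so the resulting category still has a bounded t-structure. By the fundamental theorem, $K_{-1-r}$ of the original category is a summand of $K_{-1}$ of the new one, and hence is zero.

*Step 3: the computation.* By dévissage and Quillen's theorem on graded rings [Qui, §§5–6], applied to the polynomial $\mathbb F_p$-algebra $A_*/I_n$, we have
$$K(\mathcal H)\simeq K(\mathbb F_p)[t^{\pm1}],\qquad [A_*/I_n]\mapsto1.$$
For $M\in\mathcal H$, the complex $M/\tau$ has homotopy $M$ in degree $0$ and $M(-1)$ in degree $3$, naturally in $M$. By additivity, $K'(\mathcal N)\to K'(\mathcal P)\simeq K'(\mathcal P_0)$ is multiplication by $1-t^{-1}$. This map is injective on homotopy groups, and its cofiber is $K'(\mathbb F_p)$.

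Finally, $K'_*(\mathbb S_p)$ acts on $K'_*(\mathcal P_0)$ through its surjection onto $K'_*(\mathbb F_p)$. This gives the last claim. ∎

## 6 The K-theory of the chromatic filtration

We now compare the sequences (1) and (4) by induction on the height.

### 6.1 Finite spectra of type $n$

**Theorem 6.1.** *For $n\ge1$, base change gives an equivalence*
$$\alpha_n\colon K'(\mathrm{Sp}^\omega_{\ge n})\to K'(\mathcal M_n)\simeq K'(\mathbb F_p).$$
*On $\pi_0$ it is given by $\chi_n$. In particular, $K_0(\mathrm{Sp}^\omega_{\ge n})$ is the direct sum of $\mathbb Z$ and a $p$-primary torsion group.*

*Proof.* The formula defining $\chi_n$ makes sense on $\mathcal M_n$. It is additive and takes the value $1$ on $MU/I_n$. So it is the isomorphism $K'_0(\mathcal M_n)\cong\mathbb Z[1/p]$ of Proposition 5.2.

*Surjectivity.* By the periodicity theorem [HS], there is a finite spectrum $X$ of type $n$ with
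$$BP_*X=BP_*/(p^{a_0},v_1^{a_1},\dots,v_{n-1}^{a_{n-1}})$$
and all $a_i$ powers of $p$. Then $\chi_n(X)=a_0\cdots a_{n-1}$ is a unit of $\mathbb Z[1/p]$. So the image of $\pi_*\alpha_n$ contains $[MU/I_n]$. The map is $K'_*(\mathbb S_p)$-linear, so it is onto by Proposition 5.2.

*Injectivity.* For $n=1$, Lemma 5.1 identifies $K'(\mathrm{Sp}^\omega_{\ge1})$ with the fiber of $K'(\mathbb Z_{(p)})\to K'(\mathbb Q)$. This identification factors through $\alpha_1$, so $\pi_*\alpha_1$ is injective.

Suppose that $\alpha_n$ is an equivalence. Let $\beta\colon K'(\mathcal T_n)\to K'(\mathcal T_n(MU))$ be base change. It is injective on homotopy groups by Theorem 4.5.

Let $z\in K'_i(\mathrm{Sp}^\omega_{\ge n+1})$ satisfy $\alpha_{n+1}z=0$. Since $\alpha_n$ is injective, $z$ vanishes in $K'_i(\mathrm{Sp}^\omega_{\ge n})$. So $z=\partial y$ for some $y\in K'_{i+1}(\mathcal T_n)$. Then $\partial\beta y=0$, so $\beta y$ comes from $K'_{i+1}(\mathcal M_n)$. Since $\alpha_n$ is surjective and $\beta$ is injective, $y$ comes from $K'_{i+1}(\mathrm{Sp}^\omega_{\ge n})$. Hence $z=0$. ∎

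**Corollary 6.2.** *Let $n\ge1$.*

1. *For all $i\in\mathbb Z$ there are short exact sequences*
$$0\to K'_i(\mathbb F_p)\to K'_i(\mathrm{Sp}^\omega_{T(n)})\to K'_{i-1}(\mathbb F_p)\to0,$$
$$0\to K'_i(\mathbb Z_{(p)})\to K'_i(L_n^f\mathbb S)\to K'_{i-1}(\mathbb F_p)\to0.$$
2. *Let $X$ be a finite spectrum of type $n$ with $\chi_n(X)\ne0$, and let $Y\in\mathrm{Sp}^\omega_{\ge n}$. For some $k\ge1$, the sum $Y^{\oplus k}$ can be built from $X$ by shifts and cofibers, without retracts.*
3. *If $Y$ is a compact $T(n)$-local spectrum, then for some $a$ the sum $Y^{\oplus p^a}$ is the localization of a finite spectrum of type $\ge n$.*

*Proof.* The module $MU/I_{n+1}$ is the cofiber of an even self-map of $MU/I_n$, so its class in $K_0(\mathcal M_n)$ is zero. By Proposition 5.2 and Theorem 6.1, the map
$$K'_*(\mathrm{Sp}^\omega_{\ge n+1})\to K'_*(\mathrm{Sp}^\omega_{\ge n})$$
is zero. Hence so is the map from $K'_*(\mathrm{Sp}^\omega_{\ge n+1})$ to $K'_*(\mathbb S)$. The localization sequences give (1).

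For the other claims we use Thomason's theorem [Tho]: an object lies in a dense full stable subcategory if and only if its $K_0$-class comes from that subcategory.

In (2), the stable subcategory generated by $X$ is dense by the thick subcategory theorem. By Theorem 6.1, a positive multiple of $[Y]$ is a multiple of $[X]$.

In (3), the localizations of finite spectra of type $\ge n$ form a dense full stable subcategory of $\mathcal T_n$. The map $K'_0(\mathrm{Sp}^\omega_{\ge n})\to K'_0(\mathcal T_n)$ is onto because $K'_{-1}(\mathbb F_p)=0$. ∎

### 6.2 Finite and Morava localizations

**Theorem 6.3.** *For every ring spectrum $R$ and every $n\ge1$, the maps*
$$K'(L_n^fR)\to K'(L_nR),\qquad K'(\mathrm{Sp}^\omega_{T(n)})\to K'(\mathrm{Sp}^\omega_{K(n)})$$
*are equivalences.*

*Proof.* Consider the finitary localizing invariant
$$\mathbb E(\mathcal C)=\operatorname{cofib}\Big(K'\big(\mathcal C\otimes\operatorname{Perf}(R)\big)\to K'\big(\mathcal C\otimes\operatorname{Perf}(L_nR)\big)\Big).$$

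For $1\le j\le n$, the endomorphism ring of the generator of $\mathcal T_j(MU)$ is $L_n$-local. Therefore $\mathbb E(\mathcal T_j(MU))=0$. Since $p$ is invertible on $\mathbb E$, Theorem 4.5 at height $j$ gives $\mathbb E(\mathcal T_j)=0$.

We also have $\mathbb E(\operatorname{Perf}(\mathbb Q))=0$. By induction along the second sequence in (1), it follows that $\mathbb E(\operatorname{Perf}(L_n^f\mathbb S))=0$. This is the first claim.

For the second, take $R=\mathbb S$ and use $\mathbb E(\mathcal T_n)=0$. The category $\mathcal T_n\otimes\operatorname{Perf}(L_n\mathbb S)$ is the thick subcategory generated by $L_nF$, which is $\mathrm{Sp}^\omega_{K(n)}$ by [HoSt]. ∎
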